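\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath, amssymb}
\usepackage{hyperref}

\title[Maximal adelic images]{Maximal adelic Galois images for almost all modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frob}{Frob}
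\DeclareMathOperator{\Spl}{Spl}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Hyp}{Hyp}
\DeclareMathOperator{\tr}{tr}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\frm}{\mathfrak{m}}
\newcommand{\frn}{\mathfrak{n}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\frq}{\mathfrak{q}}
\newcommand{\frQ}{\mathfrak{Q}}
\newcommand{\sltwo}{\mathfrak{sl}_2}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\Qpb}{\overline{\QQ}_p}
\newcommand{\Fpb}{\overline{\FF}_p}
\newcommand{\stbt}[4]{\left(\begin{smallmatrix}#1 & #2 \\ #3 & #4\end{smallmatrix}\right)}
\numberwithin{equation}{subsection}

\begin{document}

\begin{abstract}
 We prove that almost every newform of a given even weight and trivial character has no exceptional prime of odd residue characteristic, and that away from $6$ its adelic Galois image is the largest group compatible with its traces and determinant. The same holds for the joint image of several newforms. These results come from a large image theorem for semistable Galois representations of any dimension $n$, which is uniform in the conductor and the coefficient field. When $n$ is a prime power, we also deduce that almost all automorphic forms of Steinberg level on a definite unitary group in $n$ variables have residual image containing $\SL_n$ or $\SU_n$ at every prime $p \ge 2n+2$.
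\end{abstract}

\maketitle

\section*{Introduction}

For an elliptic curve over $\QQ$ without complex multiplication, Serre \cite{serre72} proved that the Galois group acts on the torsion points through an open subgroup of $\GL_2(\hat\ZZ)$. This leaves the question of which subgroup it is. For a typical curve the answer is known. When the curves are ordered by height,
\begin{enumerate}
 \item[(I)] almost all of them have surjective mod $p$ representation for every $p$ (Duke \cite{duke});
 \item[(II)] almost all of them have the largest possible adelic image (Jones \cite{jones10});
 \item[(III)] almost all pairs of them have the largest possible joint image (Jones \cite{jones13}).
\end{enumerate}

Building on work of Momose and Ribet, Loeffler \cite{loeffler} extended Serre's theorem to non-CM newforms, and to finite collections of them. His theorems allow a finite set of bad primes, depending on the form. The known bounds for this set \cite{BD} grow with the level. The purpose of the present paper is to prove analogues of (I)--(III) for newforms, and of (I) in higher rank. The proofs for elliptic curves apply the large sieve to the coefficients of a Weierstrass equation. Newforms have no such parameters, and their coefficient fields have unbounded degree, so we shall need a different method.

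Let $f$ be a newform with coefficient field $L_f$, and let $\rho_{f,p}: G_\QQ \to \GL_2(L_f \otimes \QQ_p)$ be its Galois representation. Write $R_{f,p}$ for the $\ZZ_p$-algebra generated by the traces of $\rho_{f,p}$, and put $R_f = \prod_{p \ge 5} R_{f,p}$ and $\hat\ZZ' = \prod_{p \ge 5} \ZZ_p$.

\begin{introthm}\label{thmA}
 Fix an even integer $k \ge 2$, and order the newforms of weight $k$ and trivial character by level. Outside a set of density zero, they have the following properties.
 \begin{enumerate}
  \item For every odd $p$ and every prime of $L_f$ above $p$, the residual image contains a conjugate of $\SL_2(\FF_p)$.
  \item In a suitable basis, the image of $\prod_{p \ge 5} \rho_{f,p}$ is the group of all $x \in \GL_2(R_f)$ whose determinant is a $(k-1)$-th power in $\hat\ZZ'^\times$.
 \end{enumerate}
 For almost all tuples of newforms of given even weights, the only relations between the resulting prime-to-$6$ representations are those imposed by the cyclotomic character.
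\end{introthm}

This is proved in \S\S \ref{sect:one}--\ref{sect:joint}; see Theorem \ref{thm:joint} for the precise form of the last assertion. The main input is the following uniformity theorem, proved in \S \ref{sect:semistable}, which involves no averaging and no automorphic forms.

\begin{introthm}\label{thmB}
 Let $K$ be a number field, and let $n \ge 2$ and $w \ge 0$ be integers. There are two places $\frq_1, \frq_2$ of $K$, of distinct prime norms $q_1, q_2$, with the following property. Let $p \nmid n$, and let $\rho: G_K \to \GL_n(\Qpb)$ be semistable at all finite places, with Hodge--Tate weights in $[-w,w]$. Suppose that whenever $q_i \ne p$, the eigenvalues of geometric Frobenius at $\frq_i$ are
 \[ \zeta_i,\ \zeta_i q_i,\ \dots,\ \zeta_i q_i^{n-1}, \qquad \text{with $\zeta_i$ a primitive $n$-th root of unity.} \]
 Then the reduction $\bar\rho$ is irreducible. If $n$ is a prime power and $p \ge 2n+2$, its image contains a conjugate of $\SL_n(\FF)$ or $\SU_n(\FF)$, for a finite field $\FF$ of characteristic $p$.
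\end{introthm}

The local condition is satisfied by a suitable unramified twist of the Steinberg representation. There is great freedom in the choice of the two places, and for this reason a typical form of large level satisfies the condition somewhere. In \S \ref{sect:unitary} we obtain the following.

\begin{introthm}\label{thmC}
 Let $n$ be a prime power. Consider the automorphic representations of a definite unitary group in $n$ variables with trivial central character, fixed weight, fixed auxiliary level and varying Steinberg level, as in \S \ref{sect:unitarysetup}. Almost all of them have irreducible residual representation at every prime $p \nmid n$, and residual image containing a conjugate of $\SL_n(\FF)$ or $\SU_n(\FF)$ at every prime $p \ge 2n+2$. The same holds for arbitrary $n$ if suitable types are prescribed at two auxiliary places.
\end{introthm}

The idea behind Theorem \ref{thmB} is to make the root of unity $\zeta_i$ behave like a central element of the subgroup generated by the unipotent elements of the image. This subgroup then fixes no tensor of degree less than $n$, and very few groups have that property.

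Several ingredients have precedents. The treatment of large $p$ by tame inertia and class field theory follows Serre \cite{serre72}. The choice of an auxiliary prime which splits in all small fields is modelled on the good-dihedral primes of Khare--Wintenberger \cite{KW} and Khare--Larsen--Savin \cite{KLS}. Dieulefait and Wiese \cite{DW} used such primes to construct special families of newforms with no exceptional prime, and their construction was extended in \cite{DZ, hatley}. Those forms have prescribed supercuspidal components, and they make up a set of density zero. In weight $2$ and squarefree level, part (1) of Theorem \ref{thmA} is close to what follows from Ribet's work on semistable representations \cite{ribet97}, together with the constraints on the signs of Eisenstein ideals found by Ribet and Yoo \cite{yoo}. In higher rank, results such as Larsen's \cite{larsen} treat one compatible system at a time, and exclude a set of primes which depends on the system.

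We do not determine the adelic image at $2$ and $3$. The hypothesis $p \nmid n$ in Theorem \ref{thmB} cannot be dropped (Remark \ref{rem:sharp}).

\section{Some finite and profinite group theory}

\subsection{Linear groups without invariants of small degree}

Let $V$ be a vector space of dimension $n \ge 2$ over $\Fpb$, and let $\Gamma \subset \GL(V)$ be a finite group. We write $\Gamma^+$ for the normal subgroup generated by the elements of $p$-power order. The quotient $\Gamma/\Gamma^+$ has order prime to $p$.

\begin{definition}
 The group $\Gamma$ is \emph{ample} if $(V^{\otimes d})^{\Gamma^+} = 0$ for $0 < d < n$.
\end{definition}

A finite group containing an ample subgroup is itself ample.

\begin{proposition}\label{prop:ample}
 Suppose that $\Gamma$ is ample.
 \begin{enumerate}
  \item The group $\Gamma^+$ acts irreducibly on $V$.
  \item If $n = 2$ and $p$ is odd, then $\Gamma^+$ contains a conjugate of $\SL_2(\FF_p)$. If also $p \ge 5$, it is conjugate to $\SL_2(\FF_0)$ for some finite field $\FF_0$.
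  \item If $p \ge 2n+2$, then $V = V_1 \otimes \dots \otimes V_r$, where the dimensions $n_i = \dim V_i \ge 2$ are pairwise coprime, and $\Gamma^+$ is the image of a product of groups $\Gamma_i \subset \GL(V_i)$, each conjugate to $\SL_{n_i}(\FF_i)$ or $\SU_{n_i}(\FF_i)$ for a finite field $\FF_i$. In particular $r = 1$ if $n$ is a prime power.
 \end{enumerate}
\end{proposition}

\begin{proof}
 Let $W$ be a $\Gamma^+$-stable subspace of dimension $d > 0$. Antisymmetrizing a basis of $W$ gives a nonzero element of $V^{\otimes d}$ on which $\Gamma^+$ acts by $\det W$. This character is trivial, since $\Gamma^+$ is generated by unipotent elements. Hence $d = n$, which proves (1).

 By Dickson's classification, an irreducible finite subgroup of $\SL_2(\Fpb)$ generated by unipotent elements, with $p$ odd, is either conjugate to some $\SL_2(\FF_0)$, or is the binary icosahedral group with $p = 3$. The latter contains a conjugate of $\SL_2(\FF_3)$. This proves (2).

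 For (3) we use \cite[Proposition 7]{GHTT}, which rests on a theorem of Guralnick and on the classification of finite simple groups. Applied to $\Gamma^+$, it provides a simply connected semisimple group $\mathbf{G}$ over $\FF_p$, and a representation of $\mathbf{G}_{\Fpb}$ on $V$, such that $\mathbf{G}(\FF_p)$ has image $\Gamma^+$ and every weight $\mu$ of $V$ satisfies $\sum_\alpha |\langle \mu, \alpha^\vee\rangle| < 2n$, the sum being over all roots. By (1), we have $V = \bigotimes V_i$, where $V_i$ is an irreducible representation, of highest weight $\lambda_i \ne 0$ and dimension $n_i$, of a simple factor $\mathbf{G}_i$ of $\mathbf{G}_{\Fpb}$. The remaining factors act trivially.

 Let $h_i$ be the Coxeter number of $\mathbf{G}_i$, and let $s_i = \sum_{\alpha > 0} \langle \lambda_i, \alpha^\vee \rangle$, so that $s_i < n$. Each simple coroot occurs in a positive coroot of each height $1, \dots, h_i - 1$, so $h_i - 1 \le s_i$. If $\delta_i$ is half the sum of the positive roots, it follows that $\langle \lambda_i + \delta_i, \alpha^\vee \rangle \le 2 s_i < p$ for all $\alpha$. Therefore $V_i$ is the reduction of a lattice in the irreducible characteristic zero representation $\tilde V_i$ of highest weight $\lambda_i$ \cite[II.5.6]{jantzen}. If $\tilde V_i^{\otimes d}$ has a nonzero invariant then so has $V_i^{\otimes d}$, by reduction of a primitive invariant vector.

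 We claim that $\tilde V_i^{\otimes h_i}$ has a nonzero invariant. Write $\tilde V(\mu)$ for the irreducible representation with extremal weight $\mu$. The PRV conjecture, proved by Kumar \cite{kumar} and by Mathieu, says that $\tilde V(\mu + \nu)$ occurs in $\tilde V(\mu) \otimes \tilde V(\nu)$ for all weights $\mu, \nu$. A Coxeter element $c$ has order $h_i$ and no nonzero fixed vector, so $\lambda_i + c\lambda_i + \dots + c^{h_i - 1}\lambda_i = 0$. The claim follows by adding these weights one at a time.

 The table of smallest representations shows that $h_i \le n_i$, with equality only for the standard representation of $\SL_{n_i}$, its dual, and the standard representation of $\operatorname{Sp}_{n_i}$. The last of these has an invariant in degree $2$. Thus $V_i^{\otimes d_i}$ has a nonzero invariant for some $0 < d_i \le n_i$, and we can take $d_i < n_i$ unless $\mathbf{G}_i = \SL_{n_i}$ and $V_i$ is standard or dual to it.

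 If $d$ is the least common multiple of the $d_i$, then $V^{\otimes d}$ has a nonzero invariant. Ampleness gives $d \ge n = \prod n_i \ge \prod d_i$. So $d_i = n_i$ for all $i$, and these integers are pairwise coprime. Finally, $\mathbf{G}$ is a product of restrictions of scalars of absolutely almost simple groups. The geometric factors of one such restriction all have the same type, so at most one of them acts nontrivially on $V$. The forms of $\SL_{n_i}$ over a finite field are $\SL_{n_i}$ and $\SU_{n_i}$, and (3) follows.
\end{proof}

\subsection{Subgroups of $\GL_2$ over local rings}

In this subsection a \emph{local ring} means a finite local $\ZZ_p$-algebra with $p \ge 5$. For such a ring $R$, with residue field $\FF$, the group $\SL_2(R)$ is perfect, and the kernel of $\SL_2(R) \to \PSL_2(\FF)$ is prosolvable. So this kernel is the only maximal open normal subgroup. The next result is a variant of a lemma of Boston \cite{boston}; we give the proof in order to cover the field $\FF_5$.

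\begin{proposition}\label{prop:lift}
 Let $R$ be a local ring with residue field $\FF$, and let $U \subset \GL_2(R)$ be a closed subgroup. Suppose that:
 \begin{itemize}
  \item $\det U$ is contained in the image of $\ZZ_p^\times$;
  \item the traces of the elements of $U$ generate $R$ as a $\ZZ_p$-algebra;
  \item the image $\bar U$ of $U$ in $\GL_2(\FF)$ contains $\SL_2(\FF)$, and equals $\GL_2(\FF)$ if $\FF = \FF_5$.
 \end{itemize}
 Then the closure $U'$ of the commutator subgroup of $U$ is $\SL_2(R)$.
\end{proposition}

\begin{proof}
 We use two facts about the adjoint module $\sltwo = \sltwo(\FF)$. First, it is absolutely irreducible under $\SL_2(\FF)$, and its traces generate $\FF$. So $\FF_p[\SL_2(\FF)]$ maps onto $\End_\FF(\sltwo)$. Hence, for an $\FF$-vector space $t$, every $\SL_2(\FF)$-stable additive subgroup of $\sltwo \otimes_\FF t$ is of the form $\sltwo \otimes_\FF t'$ with $t'$ a subspace.

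 Secondly, $H^1(\bar U, \sltwo) = 0$. For $\FF \ne \FF_5$ this follows from \cite[Lemma 2.48]{DDT}, since $\SL_2(\FF)$ has index prime to $p$ in $\bar U$. For $\FF = \FF_5$ we restrict to a Borel subgroup. The first cohomology of its unipotent radical is a line, on which $\operatorname{diag}(a,d)$ acts by $(d/a)^2$, and this character is nontrivial.

 Let $\frm$ be the maximal ideal, and write $R_1 = R/(\frm^2, p) = \FF \oplus t$. Let $U_1$ be the image of $U$ in $\GL_2(R_1)$. Its determinants lie in $\FF_p^\times$, so the kernel of $U_1 \to \bar U$ is $\sltwo \otimes t'$ for some $t' \subset t$. If $t' \ne t$, there is a quotient $\FF[\epsilon]$ of $R_1$ over which the image of $U$ maps isomorphically to $\bar U$. By the vanishing of $H^1$, this image is conjugate into $\GL_2(\FF)$, contrary to the hypothesis on traces. Thus $U_1$ contains the perfect group $\SL_2(R_1)$, and $U'$ maps onto $\SL_2(R_1)$.

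 For $j \ge 1$, the elements of $U'$ congruent to $1$ modulo $\frm^j$ define a subgroup $\sltwo \otimes t_j$ of $\sltwo \otimes \frm^j/\frm^{j+1}$. We have shown that $t_1$ maps onto $t$. Let $e = \stbt 0100$, and choose $x \in U'$ with image $1 + e$ in $\SL_2(R_1)$. Modulo $\frm^2$ we have $x = 1 + u$ with $u = e + pY$ for some matrix $Y$. Then $pu^2 = u^4 = 0$ modulo $\frm^2$, so $x^p = 1 + pe$ there, as $p \ge 5$. Hence $t_1$ contains the class of $p$, and $t_1 = \frm/\frm^2$. Taking commutators and using $[\sltwo, \sltwo] = \sltwo$, we find that $t_j = \frm^j/\frm^{j+1}$ for all $j$. Since $U'$ is closed, it equals $\SL_2(R)$.
\end{proof}

\begin{lemma}\label{lemma:goursat}
 Let $(R_i)$ be a family of local rings, with residue fields $\FF_i$ of possibly different characteristics. Let $U$ be a proper closed subgroup of $\prod \SL_2(R_i)$ which maps onto each factor. Then there are $i \ne j$ and an isomorphism $\FF_i \cong \FF_j$ under which the two maps $U \to \PSL_2(\FF_j)$ are conjugate by an element of $\PGL_2(\FF_j)$.
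\end{lemma}

\begin{proof}
 The factors are perfect, so by \cite[Lemma 5.2.2]{ribet76}, applied to finite quotients, there is a pair of factors onto whose product $U$ does not map. Goursat's lemma gives an isomorphism $\PSL_2(\FF_i) \cong \PSL_2(\FF_j)$ compatible with the maps from $U$. Every such isomorphism is the composite of a field isomorphism and a conjugation \cite[Lemma 1.1.3]{loeffler}.
\end{proof}

\section{Large image results for semistable representations}\label{sect:semistable}

\subsection{Setup}

Fix a number field $K$ and integers $n \ge 2$ and $w \ge 0$. Let $\cR_p$ be the class of continuous representations $\rho: G_K \to \GL_n(\Qpb)$ such that:
\begin{itemize}
 \item inertia acts unipotently at every finite place not dividing $p$;
 \item $\rho$ is semistable at every place dividing $p$, with Hodge--Tate weights in $[-w,w]$.
\end{itemize}
We write $\bar\rho$ for the semisimplified reduction of $\rho$, and $\Gamma_\rho$ for its image. Frobenius elements are always geometric. For a number field $E$, the set of rational primes which split completely in $E$ is denoted $\Spl(E)$.

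\begin{definition}
 A prime $q \in \Spl(K)$ different from $p$ is \emph{primitive} for $\rho \in \cR_p$ if, for some place $\frq \mid q$, the eigenvalues of $\rho(\Frob_\frq)$ are $\zeta, \zeta q, \dots, \zeta q^{n-1}$, with $\zeta$ a primitive $n$-th root of unity.
\end{definition}

The eigenvalues do not depend on the lift of Frobenius, because inertia is unipotent.

\begin{theorem}\label{thm:uniform}
 There are finite extensions $E$ and $E_p$ of $K$, one for each prime $p \nmid n$, and a number $P(q) \ge q$ for each $q \in \Spl(E)$, with the following property. If $p \nmid n$ and $\rho \in \cR_p$, then $\Gamma_\rho$ is ample provided that either
 \begin{enumerate}
  \item[(a)] some $q \in \Spl(E)$ with $p > P(q)$ is primitive for $\rho$; or
  \item[(b)] some $q \in \Spl(E_p)$ is primitive for $\rho$.
 \end{enumerate}
\end{theorem}

The two cases are proved in the next two subsections. Both use Jordan's theorem. A finite subgroup of $\GL_m(\Fpb)$ of order prime to $p$ lifts to characteristic zero, so it has an abelian normal subgroup of index at most a constant $J(m)$, which we may take to be increasing in $m$.

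\begin{proof}[Proof of Theorem \ref{thmB}, assuming Theorem \ref{thm:uniform}]
 Choose $q_1 \in \Spl(E)$. Then choose a prime $q_2 > P(q_1)$ which splits completely in $K$ and in each of the finitely many fields $E_p$ with $p \le P(q_1)$. Let $\frq_i$ be any place above $q_i$. If $p > P(q_1)$, then (a) holds with $q = q_1$. Otherwise (b) holds with $q = q_2$. Now apply Proposition \ref{prop:ample}.
\end{proof}

\begin{remark}\label{rem:sharp}
 Let $K = \QQ$ and $n = 2$. For any two primes $q_1, q_2$, a theorem of Martin \cite[Theorem 1.1]{kmartin} gives a newform of weight $2$ and squarefree level divisible by $q_1 q_2$, with $a_{q_1} = a_{q_2} = -1$, which is Eisenstein modulo a prime above $2$. So the condition $p \nmid n$ is needed. So is the condition on $\zeta$: for any $p \ge 5$ there are such newforms with $a_{q_1} = a_{q_2} = 1$ which are Eisenstein modulo a prime above $p$ \cite{yoo}.
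\end{remark}

\subsection{Big image for a fixed $p$}

\begin{proof}[Proof of Theorem \ref{thm:uniform} in case \textup{(b)}]
 Write $\Gamma = \Gamma_\rho$. By the Frattini argument, the normalizer of a Sylow $p$-subgroup of $\Gamma$ maps onto $\Gamma/\Gamma^+$. By the Schur--Zassenhaus theorem, so does a subgroup of order prime to $p$. Hence $\Gamma/\Gamma^+$ has an abelian normal subgroup of index at most $J(n)$.

 The inertia groups away from $p$ map into $\Gamma^+$. So the extension of $K$ cut out by $\Gamma/\Gamma^+$ is unramified at the finite places not dividing $p$, and is abelian of degree prime to $p$ over a field $K_0$ with $[K_0 : K] \le J(n)$. By Hermite's theorem there are finitely many possible $K_0$. For each of them, our extension lies in the ray class field of $K_0$ of modulus $p\infty$. Let $E_p$ be the compositum of these ray class fields with $K(\mu_p)$.

 Suppose that $q \in \Spl(E_p)$ is primitive for $\rho$. Then $\bar\rho(\Frob_\frq)$ lies in $\Gamma^+$. As $q \equiv 1 \bmod p$, all its eigenvalues are equal to the reduction of $\zeta$, which has order $n$ because $p \nmid n$. Raising it to a large power of $p$, we obtain a scalar of order $n$ in $\Gamma^+$. This scalar fixes no nonzero tensor of degree $d$ for $0 < d < n$.
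\end{proof}

\subsection{Big image for all large $p$}

Let $I_p$ be the inertia group of $\QQ_p$, which is also that of any unramified extension. Let $\theta_h: I_p \to \FF_{p^h}^\times \subset \Fpb^\times$ be a compatible system of fundamental characters. We call a character $\psi$ of $I_p$ \emph{$B$-bounded} if for some $h$ we have
\[ \psi = \theta_h^{k_0 + k_1 p + \dots + k_{h-1} p^{h-1}}, \qquad k_i \in \ZZ, \quad |k_i| \le B. \]
One can replace $h$ by any multiple, repeating the $k_i$ periodically. Thus the bounds add when characters are multiplied or divided.

\begin{lemma}\label{lemma:tame}
 Let $\psi$ be $B$-bounded.
 \begin{enumerate}
  \item If $\psi^m = 1$, where $m \ge 1$ and $mB < p - 1$, then $\psi = 1$.
  \item If $\psi^{p^f} = \psi$ and $2B < p-1$, then one may take $h = f$.
 \end{enumerate}
\end{lemma}

\begin{proof}
 Suppose that $|c_i| < p-1$ and that $\sum_{i<h} c_i p^i$ is divisible by $p^h - 1$. The sum is less than $p^h - 1$ in absolute value, so it is zero, and reduction modulo successive powers of $p$ shows that all $c_i$ vanish. For (1), take $c_i = mk_i$. For (2), arrange that $f \mid h$ and take $c_i = k_i - k_{i-f}$, with indices modulo $h$.
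\end{proof}

We shall use the following case of Serre's conjecture on tame inertia, due to Breuil and Caruso \cite[Th\'eor\`eme 1.2]{caruso}. It follows from the statement for weights in $[0, 2w]$ by a Tate twist.

\begin{theorem}[Breuil, Caruso]\label{thm:caruso}
 Suppose that $p > 2w+1$ is unramified in $K$, and let $\rho \in \cR_p$. At each place above $p$, the characters of inertia which occur in $\bar\rho$ are $w$-bounded.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:uniform} in case \textup{(a)}]
 Put $J = J(n^n)$ and $B = nw$. Let $K_1$ be the compositum of the finitely many extensions of $K$ of degree at most $J$ which are unramified at all finite places. Let $E$ be the Galois closure over $\QQ$ of the narrow Hilbert class field of $K_1$. Let $q \in \Spl(E)$ be primitive for $\rho$. We may assume that $p$ is unramified in $K_1$ and that $p > \max(q, 2B \cdot J! + 1)$.

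 Let $V$ be the space of $\bar\rho$, and suppose that $D = (V^{\otimes d})^{\Gamma_\rho^+}$ is nonzero for some $0 < d < n$. We shall bound $p$ in terms of $q$. The image $\Delta$ of $G_K$ in $\GL(D)$ has order prime to $p$, and is unramified at the finite places not dividing $p$. Let $A \subset \Delta$ be an abelian normal subgroup of index at most $J$, and let $C$ be its centralizer in $\Delta$. The centre $Z$ of $C$ is an abelian normal subgroup of $\Delta$ containing $A$.

 The image in $\Delta$ of an inertia group above $p$ is cyclic; let $x$ be a generator. The characters of inertia on $D$ are $B$-bounded, by Theorem \ref{thm:caruso}. By Lemma \ref{lemma:tame}(1), distinct characters among them have distinct $J!$-th powers. So the semisimple elements $x$ and $x^{J!}$ have the same eigenspaces, and hence the same centralizer. Since $x^{J!} \in A$, this centralizer contains $C$. Thus $x$ commutes with $A$, so that $x \in C$, and it also commutes with $C$, so that $x \in Z$.

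 It follows that $\Delta/Z$ is unramified at all finite places. Hence $G_{K_1}$ acts on $D$ through the abelian group $Z$, and $D$ contains a character $\psi$ of $G_{K_1}$. This character is unramified away from $p\infty$, and is $B$-bounded on the inertia groups above $p$.

 For each prime $\frQ$ of $K_1$ above $q$, fix a totally positive generator $a$; this is possible by the choice of $E$. Take $\frQ$ above the place $\frq$ in the definition of primitivity. Then $\psi(\Frob_\frQ)$ is an eigenvalue of Frobenius on $V^{\otimes d}$, so it is the reduction of $\zeta^d q^j$ for some $0 \le j < n^2$. On the other hand, we may compute it by applying the product formula of class field theory to $a$. At a place above $p$ of residue degree $f$, the fundamental characters of level $f$ correspond, up to inversion, to the embeddings of the residue field in $\Fpb$. Using Lemma \ref{lemma:tame}(2), we obtain
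 \begin{equation}\label{eq:cft}
  \zeta^d q^j \equiv \prod_{\tau: K_1 \to \Qpb} \tau(a)^{k_\tau}, \qquad |k_\tau| \le B,
 \end{equation}
 modulo the maximal ideal of $\overline{\ZZ}_p$.

 The two sides of \eqref{eq:cft} are different algebraic numbers. Indeed, $q$ splits completely in the Galois closure of $K_1$, so the $\tau(a)$ are pairwise coprime non-units. Their product is $q$, since $a$ is totally positive. Equality would therefore force $k_\tau = j$ for all $\tau$, and then $\zeta^d = 1$, which is false for $0 < d < n$.

 The difference of the two sides thus belongs to a finite set of nonzero algebraic numbers depending only on $K$, $n$, $w$ and $q$. It can vanish modulo a prime above $p$ for only finitely many $p$. We take $P(q)$ larger than all of these, and than the primes excluded at the start.
\end{proof}

\subsection{Families}

By a \emph{family} we mean a set $\cF$ in which each member $f$ has a size, a positive multiplicity, and an associated set $\Prim(f)$ of primes, and which has finitely many members of bounded size. Densities are computed by counting members of size at most $X$, with multiplicity, as $X \to \infty$. ``Almost all'' means outside a set of density zero.

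\begin{definition}
 A set $\cP$ of primes \emph{sifts} $\cF$ if the upper density of
 \[ \{ f \in \cF : \Prim(f) \cap \cP \cap [1,Y] = \varnothing \} \]
 tends to $0$ as $Y \to \infty$.
\end{definition}

\begin{lemma}\label{lemma:sift}
 For each prime $p$ let $\cB_p$ be a subset of $\cF$. Suppose that:
 \begin{enumerate}
  \item[(a)] there is a set $\cP$ which sifts $\cF$, and a bound $P(q)$ for each $q \in \cP$, such that $q \notin \Prim(f)$ whenever $f \in \cB_p$ and $p > P(q)$;
  \item[(b)] for each $p$ there is a set $\cP_p$ which sifts $\cF$ and is disjoint from $\Prim(f)$ for all $f \in \cB_p$.
 \end{enumerate}
 Then $\bigcup_p \cB_p$ has density zero.
\end{lemma}

\begin{proof}
 Given $Y$, let $P$ be the maximum of the $P(q)$ with $q \in \cP \cap [1,Y]$. By (a), the upper density of $\bigcup_{p > P} \cB_p$ tends to $0$ as $Y \to \infty$. By (b), each of the finitely many other $\cB_p$ has density zero.
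\end{proof}

\section{Maximal image for almost all modular forms}\label{sect:one}

\subsection{Setup}

Fix an even integer $k \ge 2$. Let $\cF_k$ be the family of normalized newforms of weight $k$ and trivial character. Each form has multiplicity one, so Galois conjugates are counted separately, and its size is its level $N_f$. There are $O_k(N)$ members of level $N$, and $\asymp_k X^2$ members of level at most $X$ \cite{gmartin}. We set
\[ \Prim(f) = \{ q : q \,\|\, N_f \text{ and } a_q(f) = -q^{k/2-1} \}. \]
These are the primes exactly dividing $N_f$ at which the Atkin--Lehner sign is $+1$.

\begin{proposition}\label{prop:signs}
 Every set $\cP$ of primes with $\sum_{q \in \cP} 1/q = \infty$ sifts $\cF_k$.
\end{proposition}

\begin{proof}
 We need only a weak form of the equidistribution of signs; see \cite{ross} for precise results. Fix a squarefree $d > 1$, and let $N'$ be prime to $d$. The trace $T(N')$ of $W_d$ on $S_k(\Gamma_0(dN'))$ is $O_{k,d,\epsilon}(N'^{1/2+\epsilon})$, by the trace formula of \cite{SZ}. The oldforms coming from a newform whose level is not divisible by $d$ contribute zero to this trace. So the traces $T^{\mathrm{new}}$ on the new subspaces satisfy $T(N') = \sum_{N'' \mid N'} \sigma_0(N'/N'') T^{\mathrm{new}}(N'')$. By M\"obius inversion they obey the same bound.

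 Fix $Y$, and let $t(N)$ be the number of $q \in \cP \cap [1,Y]$ with $q \,\|\, N$. Taking the trace of the product of the projectors $(1 - W_q)/2$, we find that the number of newforms of level $N$ with sign $-1$ at all these primes is
 \[ 2^{-t(N)} \dim S_k^{\mathrm{new}}(\Gamma_0(N)) + O_{k,Y}(N^{3/4}). \]
 The function $2^{-t(N)}$ is periodic, with mean value $\prod_{q \in \cP,\, q \le Y} \big(1 - \frac{q-1}{2q^2}\big)$. The upper density in question is at most a constant, depending only on $k$, times this product. It therefore tends to $0$.
\end{proof}

Let $M(f)$ be the product of the prime powers $\ell^e \,\|\, N_f$ with $e \ge 2$. The sum of the reciprocals of the powerful numbers converges, so the upper density of the forms with $M(f) > M_0$ tends to $0$ as $M_0 \to \infty$. In proving that a set has density zero, we may therefore fix $M(f) = M$.

We normalize $\rho_{f,p}$ as in \cite{loeffler}, so that $\Frob_\ell$ has trace $a_\ell(f)$ and the determinant is $\chi^{1-k}$, with $\chi$ the cyclotomic character. An embedding $\iota: L_f \to \Qpb$ gives a representation $\rho_{f,\iota}$ over $\Qpb$, and we put $r_{f,\iota} = \rho_{f,\iota} \otimes \chi^{k/2-1}$. The twist does not change the subgroup $\Gamma^+$ of the residual image.

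Local--global compatibility \cite{carayol86, saito} has the following consequences. The representation $r_{f,\iota}$ is semistable at all primes not dividing $M$. If $q \in \Prim(f)$ and $q \ne p$, the eigenvalues of $r_{f,\iota}(\Frob_q)$ are $-1$ and $-q$. At a prime dividing $M$ the conductor is bounded, so only finitely many inertial types occur. Hence there is a Galois extension $K/\QQ$, depending only on $M$, such that $r_{f,\iota}|_{G_K} \in \cR_p$ for all $p$, all $\iota$ and all $f$ with $M(f) = M$. Here $n = 2$ and $w = k$.

\subsection{Exceptional primes and twists}

\begin{theorem}\label{thm:noexc}
 For almost all $f \in \cF_k$, the image of $\bar\rho_{f,\iota}$ is ample for every odd $p$ and every $\iota: L_f \to \Qpb$. In particular it contains a conjugate of $\SL_2(\FF_p)$.
\end{theorem}

\begin{proof}
 Fix $M$ and $K$ as above. For odd $p$, let $\cB_p$ consist of the $f$ with $M(f) = M$ such that $\bar r_{f,\iota}(G_K)$ fails to be ample for some $\iota$. By Theorem \ref{thm:uniform} and Proposition \ref{prop:signs}, Lemma \ref{lemma:sift} applies with $\cP = \Spl(E)$ and $\cP_p = \Spl(E_p) \setminus \{p\}$. The last assertion is Proposition \ref{prop:ample}(2).
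\end{proof}

To determine the image exactly, we must also rule out inner twists modulo $p$.

\begin{proposition}\label{prop:notwist}
 For almost all $f \in \cF_k$ the following holds. If $p \ge 5$ and $\bar\rho_{f,\iota} \cong \bar\rho_{f,\iota'} \otimes \eta$, for embeddings $\iota, \iota': L_f \to \Qpb$ and a character $\eta$, then $\eta = 1$.
\end{proposition}

\begin{proof}
 Fix $M$ and $K$. Comparing determinants gives $\eta^2 = 1$. At a prime not dividing $pM$, inertia is unipotent in both representations, so $\eta$ is unramified. If $p > 4k+1$ is unramified in $K$, then $\eta|_{I_p}$ is $2k$-bounded by Theorem \ref{thm:caruso}, and hence trivial by Lemma \ref{lemma:tame}(1). Thus $\eta$ belongs to a finite set of Dirichlet characters of order at most $2$, depending only on $k$ and $M$.

 Fix a nontrivial $\eta$ in this set. For $p \ge 5$, let $\cB_p$ be the set of $f$ for which such an isomorphism exists in characteristic $p$. Suppose that $f \in \cB_p$, and that $q \in \Prim(f)$ satisfies $q \ne p$ and $\eta(q) = -1$. The trace of $\Frob_q$ is $-(1+q)$ in both $\bar r_{f,\iota}$ and $\bar r_{f,\iota'}$, so $p$ divides $q+1$. We may therefore apply Lemma \ref{lemma:sift} with
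 \[ \cP = \{ q : \eta(q) = -1 \}, \qquad P(q) = q+1, \qquad \cP_p = \{ q \in \cP : q \not\equiv 0, -1 \bmod p \}. \]
 The set $\cP_p$ has density at least $\frac12 - \frac1{p-1} > 0$, so it sifts $\cF_k$.
\end{proof}

\subsection{The adelic image}

Call $f \in \cF_k$ \emph{generic} if it satisfies the conclusions of Theorem \ref{thm:noexc} and Proposition \ref{prop:notwist}. Almost all $f$ are generic.

The ring $R_{f,p}$ is an order in $L_f \otimes \QQ_p$, so it is a product of local rings $R_\frm$. If $f$ is generic and $p$ is odd, the residual representations are absolutely irreducible. By \cite[Th\'eor\`eme 2]{carayol94}, we may then choose a basis in which $\rho_{f,p}$ takes values in $\GL_2(R_{f,p})$. We write $\rho_f: G_\QQ \to \GL_2(R_f)$ for the product over $p \ge 5$, and we regard $\chi$ as a surjection onto $\hat\ZZ'^\times$.

\begin{theorem}\label{thm:adelic}
 If $f$ is generic, the image of $\rho_f \times \chi$ is
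 \[ \{ (x, \lambda) \in \GL_2(R_f) \times \hat\ZZ'^\times : \det x = \lambda^{1-k} \}. \]
\end{theorem}

\begin{proof}
 It suffices to show that $G_{\QQ^{\mathrm{ab}}}$, the closure of the commutator subgroup of $G_\QQ$, maps onto $\SL_2(R_f)$. Every homomorphism $R_{f,p} \to \Fpb$ is the reduction of some $\iota$. Since $R_{f,p}$ is generated by traces, different homomorphisms give non-isomorphic representations. Genericity therefore implies:
 \begin{itemize}
  \item[$(*)$] the representations attached to two different homomorphisms $R_{f,p} \to \Fpb$ are not twists of one another.
 \end{itemize}

 Fix $\frm$, with residue field $\FF \subset \Fpb$, and let $\Gamma \subset \GL_2(\FF)$ be the residual image. By Proposition \ref{prop:ample}(2), the group $\Gamma^+$ is conjugate to some $\SL_2(\FF_0)$. So $\Gamma$ is conjugate into the normalizer $\Fpb^\times \GL_2(\FF_0)$ of this group. Applying an element of $\Gal(\Fpb/\FF_0)$ thus changes the residual representation only by a twist. By $(*)$ we have $\FF \subset \FF_0$. As $\Gamma^+ \subset \SL_2(\FF)$, we conclude that $\Gamma^+ = \SL_2(\FF)$. If $\FF = \FF_5$, then $\det \Gamma = \FF_5^\times$, because $k-1$ is odd. Proposition \ref{prop:lift} now shows that $G_{\QQ^{\mathrm{ab}}}$ maps onto $\SL_2(R_\frm)$.

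 Suppose that it does not map onto $\prod_\frm \SL_2(R_\frm)$. By Lemma \ref{lemma:goursat}, there are $\frm \ne \frm'$ and an identification of their residue fields such that, after a conjugation, the two residual projective representations agree on $G_{\QQ^{\mathrm{ab}}}$. The two images of any $\sigma \in G_\QQ$ then induce the same automorphism of $\PSL_2(\FF)$. They are equal, since $\PSL_2(\FF)$ has trivial centralizer in $\PGL_2(\FF)$. So the two residual representations differ by a twist, contrary to $(*)$.
\end{proof}

This completes the proof of parts (1) and (2) of Theorem \ref{thmA}.

\begin{remark}
 The order $R_{f,p}$ is maximal for all but finitely many $p$, so a generic form has neither complex multiplication nor inner twists. For $p \ge 5$, the index of the image in the group $G(\ZZ_p)$ of \cite{loeffler} is exactly $[\SL_2(\cO_{L_f} \otimes \ZZ_p) : \SL_2(R_{f,p})]$.
\end{remark}

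\section{Joint images and special elements}\label{sect:joint}

\subsection{Congruences between two forms}

We say that almost all tuples in $\cF_{k_1} \times \dots \times \cF_{k_t}$ have some property if it fails for $o(X^{2t})$ of the tuples whose levels are all at most $X$.

We recall what we need from the work of Ribet, Carayol, Edixhoven and others on Serre's refined conjecture \cite{diamond, edixhoven}. Let $p \ge 5$, and let $\bar\rho$ be an irreducible mod $p$ representation arising from a newform of even weight $k$ and level $N$. Then $\bar\rho$ also arises from a newform whose level is the prime-to-$p$ conductor of $\bar\rho$, and whose weight lies in $[2, p^2-1]$. If $p \nmid N$, the weight may be taken in $[2,k]$.

\begin{proposition}\label{prop:pairs}
 For almost all $(f,g) \in \cF_{k_1} \times \cF_{k_2}$, there is no $p \ge 5$ for which some $\bar\rho_{f,\iota}$ is a twist of some $\bar\rho_{g,\iota'}$.
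\end{proposition}

\begin{proof}
 The pairs with $\gcd(N_f, N_g) > C_0$ have upper density $O(1/C_0)$. So we may fix the least common multiple $C$ of $M(f)$, $M(g)$ and $\gcd(N_f, N_g)$. We may also assume that $f$ and $g$ are generic.

 Suppose that $\bar\rho_{f,\iota}$ is a twist of $\bar\rho_{g,\iota'}$. A prime $\ell \nmid pC$ divides $N_f N_g$ at most once. One of the two representations is therefore unramified at $\ell$. In the other, inertia acts by unipotent scalars, and hence trivially. At the primes dividing $C$, the exponents of $N_f$ and $N_g$ are at most that of $C$. So both prime-to-$p$ conductors divide $C$.

 Let $\mathcal{H}$ be the finite set of newforms of level dividing $C$, of any character, and of weight between $2$ and $\max(k_1,k_2)$. If $p \nmid C$, then one of $N_f, N_g$ is prime to $p$, so $\bar\rho_{f,\iota}$ is a twist of a reduction of a member of $\mathcal{H}$. For $p \ge 5$, let $\cB_p$ be the set of $f \in \cF_{k_1}$ for which some $\bar\rho_{f,\iota}$ is irreducible, has conductor dividing $C$, and is such a twist if $p \nmid C$. It is enough to check the hypotheses of Lemma \ref{lemma:sift}.

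 For (a), take $\cP$ to be the set of primes not dividing $C$. Suppose that $f \in \cB_p$, that $q \in \cP \cap \Prim(f)$, and that $p \nmid qC$. Evaluating $\tr^2/\det$ at $\Frob_q$ gives
 \[ \frac{(1+q)^2}{q} \equiv \frac{a_q(h)^2}{\varepsilon_h(q)\, q^{k_h - 1}} \]
 modulo a prime above $p$, for some $h \in \mathcal{H}$ of weight $k_h$ and character $\varepsilon_h$. The left side exceeds $4$, while Deligne's bound shows that the right side has absolute value at most $4$. So the two sides are different, and $p$ is bounded in terms of $q$, $C$, $k_1$ and $k_2$.

 For (b), note that for a given $p$ there are only finitely many irreducible modular mod $p$ representations of conductor dividing $C$. Let $\cP_p$ be the set of primes which split completely in $\QQ(\mu_p)$ and in all the fields cut out by these representations. If $f \in \cB_p$ and $q \in \cP_p$, then $\bar r_{f,\iota}(\Frob_q) = 1$. This does not have the eigenvalue $-1$, so $q \notin \Prim(f)$.
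\end{proof}

\subsection{The joint adelic image}

\begin{theorem}\label{thm:joint}
 Let $k_1, \dots, k_t \ge 2$ be even. For almost all $(f_1, \dots, f_t) \in \prod \cF_{k_i}$, the image of $\rho_{f_1} \times \dots \times \rho_{f_t} \times \chi$ is
 \[ \Big\{ (x_1, \dots, x_t, \lambda) \in \prod_i \GL_2(R_{f_i}) \times \hat\ZZ'^\times : \det x_i = \lambda^{1-k_i} \text{ for all } i \Big\}. \]
\end{theorem}

\begin{proof}
 We may assume that each $f_i$ is generic, and that each pair satisfies Proposition \ref{prop:pairs}. By Theorem \ref{thm:adelic}, the group $G_{\QQ^{\mathrm{ab}}}$ maps onto each $\SL_2(R_{f_i})$. If it did not map onto their product, Lemma \ref{lemma:goursat} and the last paragraph of the proof of that theorem would produce residual representations of two different $f_i$ which differ by a twist. This has been excluded.
\end{proof}

\subsection{Special elements}

As an illustration, we return to the hypothesis $\Hyp(\QQ(\mu_{p^\infty}), T)$ from the theory of Euler systems, studied in \cite[\S 4]{loeffler}. It asks that the reduction of the lattice $T$ be irreducible under $G_{\QQ(\mu_{p^\infty})}$, and that $T/(\tau-1)T$ be free of rank one for some $\tau$ in this group. For a generic form, Theorem \ref{thm:adelic} shows that it holds for the two-dimensional lattice at every prime not dividing $6$. For convolutions with weight one forms we have the following, in which the two levels need not be coprime.

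\begin{corollary}
 Let $f$ be generic, and let $g$ be any newform of weight one. Let $\frp$ be a prime of a field of definition of both representations, above a prime $p \ge 7$ which divides neither $N_g$ nor the order of $\rho_g(G_\QQ)$. Then $\Hyp(\QQ(\mu_{p^\infty}), T)$ holds for the tensor product lattice $T$ in $\rho_{f,\frp} \otimes \rho_{g,\frp}$.
\end{corollary}

\begin{proof}
 Let $H = G_{\QQ(\mu_{p^\infty})}$. Then $\rho_{f,\frp}(H) = \SL_2(R)$ for a quotient $R$ of some $R_\frm$, and $\rho_g(H) = \rho_g(G_\QQ)$ because $p \nmid N_g$. A finite subgroup of $\GL_2(\CC)$ has no quotient $\PSL_2(\FF)$ with $\FF$ of characteristic at least $7$. By Goursat's lemma, the image of $H$ is the product $\SL_2(R) \times \rho_g(G_\QQ)$. Both factors are residually absolutely irreducible, and hence so is the tensor product. For $\tau$ we take an element with image $\big(\stbt 1101, \rho_g(c)\big)$, where $c$ is a complex conjugation.
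\end{proof}

\section{Large image results for unitary groups}\label{sect:unitary}

\subsection{Setup}\label{sect:unitarysetup}

Let $F/F^+$ be a CM extension unramified at all finite places. Let $G$ be a totally definite unitary group in $n \ge 2$ variables for $F/F^+$, quasi-split at all finite places, with centre $Z$. At a place $v$ which splits in $F$ we identify $G(F_v^+)$ with $\GL_n(F_v^+)$. We fix the following data:
\begin{itemize}
 \item a finite set $S$ of split places;
 \item an open compact subgroup $U = \prod U_v$, hyperspecial outside $S$, such that $U_v$ has torsion-free image in $\PGL_n(F_v^+)$ for some $v \in S$;
 \item a smooth character $\tau$ of $U_S = \prod_{v \in S} U_v$ which is trivial on central elements (for example $\tau = 1$);
 \item an irreducible representation $\xi$ of $G(F^+ \otimes \mathbf{R})$ which is trivial on the centre.
\end{itemize}

A \emph{Steinberg level} is a product $\frn \ne 1$ of distinct split places outside $S$. An automorphic representation $\pi$ of $G$ with trivial central character \emph{has level $\frn$} if $\pi_\infty = \xi$, if $\Hom_{U_S}(\tau, \pi_S) \ne 0$, if $\pi_v$ is an unramified twist of the Steinberg representation for $v \mid \frn$, and if $\pi_v^{U_v} \ne 0$ at the remaining finite places. Let $\cF$ be the family of all such $\pi$. The size of $\pi$ is the norm of $\frn$, and its multiplicity is its automorphic multiplicity times $\dim \Hom_{U_S}(\tau, \pi_S)$.

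For $v \mid \frn$ we have $\pi_v = \mathrm{St} \otimes (\eta_v \circ \det)$, with $\eta_v$ unramified and $\eta_v^n = 1$. We call the value $\zeta_v \in \mu_n$ of $\eta_v$ at a uniformizer the \emph{sign} of $\pi$ at $v$.

The base change of $\pi$ to $\GL_n(\mathbf{A}_F)$ \cite{labesse} is regular algebraic and conjugate self-dual. It is cuspidal, because it has a Steinberg component. So for each $\iota: \CC \cong \Qpb$ there is a representation $r_{\pi,\iota}: G_F \to \GL_n(\Qpb)$, with Hodge--Tate weights determined by $\xi$, which satisfies local--global compatibility at all finite places, including those above $p$ \cite[Theorem 2.1.1]{BLGGT}, \cite{caraiani}. At a place above $v \mid \frn$ which does not divide $p$, the Frobenius eigenvalues are $\iota(\zeta_v)^{\pm 1}$ times $1, q_v, \dots, q_v^{n-1}$, where $q_v$ is the norm of $v$.

Only finitely many inertial types occur at the places of $S$. Hence there are a Galois extension $K/F$ and an integer $w$ such that $r_{\pi,\iota}|_{G_K} \in \cR_p$ for all $\pi$, $p$ and $\iota$. Let $\Prim(\pi)$ be the set of $q \in \Spl(K)$ lying below a place $v \mid \frn$ whose sign has order $n$. Any such $q \ne p$ is primitive for $r_{\pi,\iota}|_{G_K}$.

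\subsection{Distribution of signs}

Put $b_v = \prod_{i=1}^{n-1} (q_v^i - 1)$.

\begin{lemma}\label{lemma:count}
 There is a constant $c > 0$ such that the number of members of $\cF$ with level $\frn$ and prescribed signs is $c \prod_{v \mid \frn} (b_v/n)$, up to an error. The sum of the absolute values of the errors, over all choices of signs, is bounded independently of $\frn$.
\end{lemma}

\begin{proof}
 Let $G_\frn = \prod_{v \mid \frn} \PGL_n(F_v^+)$. Consider the space of automorphic forms with trivial central character, of type $\xi$ at infinity and $\tau$ at $S$, and fixed by $U_v$ at the other finite places prime to $\frn$. As a representation of $G_\frn$, it is a finite sum of spaces $L^2(\Lambda_j \backslash G_\frn, W_j)$. Here $\Lambda_j$ is a cocompact lattice, torsion-free by our condition on $U$, and $W_j$ is a unitary representation of $\Lambda_j$ of dimension $\dim \xi$. If $\prod_{v \mid \frn} \PGL_n(\cO_v)$ has volume one, the sum of the covolumes of the $\Lambda_j$ is the cardinality $c_0$ of $Z(\mathbf{A}^\infty) G(F^+) \backslash G(\mathbf{A}^\infty)/U$, which is independent of $\frn$.

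 Let $\eta$ be the character of $G_\frn$ given by the prescribed signs. By Serre's computation of the Euler--Poincar\'e measure \cite{serre71}, the Euler characteristic of $\bigoplus_j H^*(\Lambda_j, W_j \otimes \eta^{-1})$ is
 \[ c_0 \dim \xi \prod_{v \mid \frn} \frac{(-1)^{n-1} b_v}{n}. \]
 The same cohomology is the sum of the continuous cohomology groups $H^*(G_\frn, \pi_\frn \otimes \eta^{-1})$ over the constituents $\pi$ of our space. By Casselman's theorem, the only irreducible unitary representations of $\PGL_n(F_v^+)$ with nonzero cohomology are the trivial and Steinberg representations. Their cohomology is one-dimensional, in degree $0$ and $n-1$ respectively \cite[Chapters XI and XIII]{BW}.

 If one component $\pi_v$ with $v \mid \frn$ is a character, then so is $\pi$, by strong approximation. The automorphic characters which contribute have fixed infinity type and bounded conductor, so their number is bounded, and each contributes for a single $\eta$. Every other contributing $\pi$ has level $\frn$ and the prescribed signs, and adds $\prod_{v \mid \frn} (-1)^{n-1}$ times its multiplicity. The lemma follows with $c = c_0 \dim \xi$.
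\end{proof}

\begin{proposition}\label{prop:signsU}
 Every subset $\cP \subset \Spl(K)$ with $\sum_{q \in \cP} 1/q = \infty$ sifts $\cF$.
\end{proposition}

\begin{proof}
 Let $D = n(n-1)/2$ and $\theta = 1 - \varphi(n)/n < 1$. Define
 \[ g(m) = m^{-D} \sum_{\mathrm{N}\frn = m} \ \prod_{v \mid \frn} b_v, \qquad g(1) = 1. \]
 Let $T_Y$ be the set of places of $F^+$ outside $S$ which lie above $\cP \cap [1,Y]$. Define $g_Y$ in the same way as $g$, but with $\theta b_v$ in place of $b_v$ for $v \in T_Y$. By Lemma \ref{lemma:count}, the number of members of size at most $X$ is $c \sum_{m \le X} m^D g(m) + O(X)$. The number of those with $\Prim(\pi) \cap \cP \cap [1,Y] = \varnothing$ is given by the same formula with $g_Y$.

 The functions $g$ and $g_Y$ are nonnegative, multiplicative and bounded on prime powers. By Chebotarev's theorem, both have mean value $1/2$ on the primes. Wirsing's theorem \cite{wirsing} and partial summation give
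 \[ \sum_{m \le X} m^D g(m) \sim \kappa\, \frac{X^{D+1}}{\log X} \prod_{\ell \le X} \sum_{j \ge 0} \frac{g(\ell^j)}{\ell^j}, \]
 and likewise for $g_Y$, with the same constant $\kappa > 0$. The density in question is therefore
 \[ \prod_{v \in T_Y} \frac{1 + \theta b_v q_v^{-D-1}}{1 + b_v q_v^{-D-1}}. \]
 Since $b_v \sim q_v^D$, this tends to $0$ as $Y \to \infty$.
\end{proof}

\subsection{Big image at every prime}

When $n$ is not a prime power we shall impose the following condition, which can always be arranged by a suitable choice of $S$, $U$ and $\tau$.
\begin{itemize}
 \item[(T)] There are two places $v \in S$, of different residue characteristics, at which $U_v$ is an Iwahori subgroup and $\tau_v$ is the character $(\mu, \dots, \mu, \mu^{1-n})$ of its finite torus, with $\mu$ of prime order $\ell$ and $n < \ell < 2n$.
\end{itemize}

The next result is the precise form of Theorem \ref{thmC}.

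\begin{theorem}
 For almost all $\pi \in \cF$, the following hold simultaneously for all primes $p$ and all $\iota: \CC \cong \Qpb$.
 \begin{enumerate}
  \item If $p \nmid n$, then $\bar r_{\pi,\iota}(G_K)$ is ample. In particular $\bar r_{\pi,\iota}$ is irreducible.
  \item Suppose that $n$ is a prime power, or that \textup{(T)} holds. If $p \ge 2n+2$, the image of $\bar r_{\pi,\iota}$ has a normal subgroup conjugate to $\SL_n(\FF)$ or $\SU_n(\FF)$, for a finite field $\FF$ of characteristic $p$.
 \end{enumerate}
\end{theorem}

\begin{proof}
 For $p \nmid n$, let $\cB_p$ be the set of $\pi$ for which (1) fails for some $\iota$. By Theorem \ref{thm:uniform} and Proposition \ref{prop:signsU}, Lemma \ref{lemma:sift} applies with $\cP = \Spl(E)$ and $\cP_p = \Spl(E_p) \setminus \{p\}$. This proves (1).

 Now let $p \ge 2n+2$, and put $\Gamma = \bar r_{\pi,\iota}(G_K)$. The group $\Gamma^+$ is normal in the full image, since $K/F$ is Galois. Its structure is given by Proposition \ref{prop:ample}(3), and we have to show that there is only one tensor factor. This is automatic if $n$ is a prime power.

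 Suppose instead that (T) holds, and choose one of its two places $v$ which does not divide $p$. Then $\pi_v$ is a subquotient of a principal series induced from an extension of $\tau_v$ \cite{roche}. As $\ell \nmid np$, local--global compatibility shows that the image of $\bar r_{\pi,\iota}$ contains a semisimple element $s$ with an eigenvalue of multiplicity exactly $n-1$.

 This element permutes the quasi-simple factors $\Gamma_i$ of $\Gamma^+$. Their linear spans $\End(V_i)$ have different dimensions, so $s$ normalizes each of them. By the Skolem--Noether theorem, $s$ is a tensor product of automorphisms of the $V_i$. If there were more than one factor, we could write $s = s' \otimes s''$, with semisimple factors of sizes $n', n'' \ge 2$ and with $s'$ not scalar. Every eigenvalue of $s$ would then have multiplicity at most $(n'-1)n'' \le n-2$. This contradiction completes the proof.
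\end{proof}

\end{document}
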